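\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Om{\Omega}\def\p{\partial}
\def\e{\varepsilon}\def\E{\mathcal E}\def\HH{\mathcal H}
\def\G{\mathcal G}\def\D{\mathcal D}\def\M{\mathcal M}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\id{\operatorname{id}}

\begin{document}
\title[Integrable and measure-valued conductivities]
{CALDER\'ON'S PROBLEM IN THE PLANE FOR INTEGRABLE AND MEASURE-VALUED ANISOTROPIC CONDUCTIVITIES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove that measurements on any boundary arc determine an anisotropic conductivity $\sigma$ in the plane, up to a homeomorphism, as soon as $\sigma$ and $\sigma^{-1}$ are integrable. The conductivity may also have a singular part, such as a dense family of wires. Isothermal coordinates need not exist in this class, and the proof makes no reduction to the isotropic problem. We also show that without the condition on $\sigma^{-1}$ uniqueness can fail even when no part of the body is shielded.

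\section{INTRODUCTION}

Let $\Om\subset\R^2$ be a bounded simply connected domain with smooth boundary. A boundary voltage $\phi$ induces a potential $u$ that satisfies
$$\nabla\cdot\sigma\nabla u=0\ \text{ in }\Om,\qquad u|_{\p\Om}=\phi,$$
where the conductivity $\sigma$ is a symmetric positive matrix. The measured quantity is the dissipated power
\begin{equation}\label{Q}
\begin{gathered}
Q_\sigma(\phi)=\inf\{\E_\sigma(\varphi):\varphi\in C^1(\overline\Om),\ \varphi|_{\p\Om}=\phi\},\\
\E_\sigma(\varphi)=\int_\Om\nabla\varphi\cdot\sigma\nabla\varphi .
\end{gathered}
\end{equation}
For uniformly elliptic $\sigma$ this is the quadratic form of the Dirichlet-to-Neumann map. Two conductivities have the same form if
\begin{equation}\label{push}
\sigma_2(F(x))=\frac{DF(x)\,\sigma_1(x)\,DF(x)^t}{J_F(x)}
\end{equation}
for a diffeomorphism $F$ that fixes the boundary. The anisotropic version of Calder\'on's problem \cite{Ca} asks whether such changes of variables are the only ambiguity.

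In the plane, isotropic uniqueness was proved by Nachman \cite{Na}, by Brown and Uhlmann \cite{BU}, and for $\sigma^{\pm1}\in L^\infty$ by Astala and P\"aiv\"arinta \cite{AP}. Sylvester \cite{Sy} reduced the anisotropic problem to the isotropic one by isothermal coordinates. Astala, Lassas and P\"aiv\"arinta \cite{ALP1} carried out this reduction for $\sigma^{\pm1}\in L^\infty$. They also treated data on part of the boundary, given two different boundary conditions on the rest. For smoother coefficients one condition is enough \cite{IUY1,IUY2,GT}. In dimension three, recent preprints give uniqueness for smooth metrics and non-uniqueness for bounded scalar conductivities \cite{O1,O2}; see also \cite{CJLT}.

Invisibility cloaks \cite{GLU} show that ellipticity cannot simply be dropped. How much of it is needed is the subject of \cite{ALP2}. There uniqueness is proved under integrability conditions of exponential type for the anisotropy and of double exponential type for the determinant. It is also proved for integrable conductivities that degenerate only at the boundary and have $(\det\sigma)^{\pm1}\in L^\infty$. Unbounded scalar conductivities with one derivative are treated in \cite{CW,NRT}.

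Beyond the exponential classes the reduction to the isotropic case breaks down. For instance, let $\sigma$ have the eigenvalue $|x|^{-1}$ in the radial direction and $|x|$ in the angular direction. Its isothermal coordinate opens the origin into a disc, and the measurements show an obstacle that does not exist. Such media are called electric holograms in \cite{ALP2}. We prove that uniqueness nevertheless holds in the whole class $\sigma^{\pm1}\in L^1$, which contains these holograms, and that $\sigma$ may even be a measure.

Let $\M(\Om)$ be the class of finite Borel measures $\sigma=\sigma^a\,dx+\sigma^s$ on $\Om$, with values in the symmetric positive semidefinite matrices, such that
\begin{itemize}
\item[(M1)] $\sigma^a$ is invertible a.e.\ and $(\sigma^a)^{-1}\in L^1(\Om)$;
\item[(M2)] $\E_\sigma$ is closable: if $\varphi_k\in C^1(\overline\Om)$, $\varphi_k\to0$ in $L^1(\Om)$ and $\E_\sigma(\varphi_k-\varphi_l)\to0$, then $\E_\sigma(\varphi_k)\to0$.
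\end{itemize}
Here $\sigma^s$ is the singular part. By (M1) and the Cauchy--Schwarz inequality, $\|\nabla\varphi\|_{L^1}^2\le C\E_\sigma(\varphi)$. Hence (M2) is automatic if $\sigma^s=0$. By the trace theorem for $W^{1,1}$ it also holds if $\sigma^s$ describes countably many $C^1$ wires, each conducting in its tangential direction with a constant conductance. The completion $H(\sigma)$ of $C^1(\overline\Om)$ in the norm $\|\varphi\|_{L^1}+\E_\sigma(\varphi)^{1/2}$ is a subspace of $W^{1,1}(\Om)$.

Let $\Gamma$ be a non-empty open arc of $\p\Om$, or all of $\p\Om$. For a homeomorphism $F$ of $\Om\cup\Gamma$ we write $\sigma_2=F_*\sigma_1$ if
$$\varphi\circ F\in H(\sigma_1)\ \text{ and }\ \E_{\sigma_1}(\varphi\circ F)=\E_{\sigma_2}(\varphi)\qquad\text{for all }\varphi\in C^1_c(\Om\cup\Gamma),$$
and the same holds for $F^{-1}$ with the indices interchanged. Our main result is the following.

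\begin{Mtheorem}\label{main}
Let $\sigma_1,\sigma_2\in\M(\Om)$. Then $Q_{\sigma_1}=Q_{\sigma_2}$ on $C_c^1(\Gamma)$ if and only if $\sigma_2=F_*\sigma_1$ for a homeomorphism $F$ of $\Om\cup\Gamma$ with $F|_\Gamma=\id$.

In this case $F$ can be chosen so that $F,F^{-1}\in W^{1,1}_{loc}(\Om)$, $J_F>0$ a.e., and the densities $\sigma_1^a,\sigma_2^a$ satisfy \eqref{push} a.e. In particular, this applies to all symmetric positive definite matrix functions with $\sigma_j,\sigma_j^{-1}\in L^1(\Om)$.
\end{Mtheorem}

The proof is given in Section \ref{proof}. It uses no earlier uniqueness theorem and no $\overline\p$-equation in a spectral parameter. The idea is as follows. If $G$ and $V$ are complex potentials, the form $\im(G\,dV)$ is closed, so its integral along a curve through the body is known from outside. We take $V=\Phi\circ\chi$, where $\Phi$ is an entire function without critical points and $\chi$ is a homeomorphism. The argument principle shows that the data determine $\chi$ outside the body. If $\Phi'$ is a narrow Gaussian along a line, the integral is close to the value of $\re G$ at one interior point. The main estimate needed is the equicontinuity of the maps $\chi^{-1}$, and integrability provides it.

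Several ingredients are borrowed. For $\Phi(\zeta)=e^{ik\zeta}$ the functions $\Phi\circ\chi$ are the solutions of \cite{AP}. The estimate for inverse maps is that of Iwaniec and \v Sver\'ak \cite{IS}; see also \cite{ALP2}. Reflection across the inaccessible boundary was used in \cite{ALP1}, and quadratic phases were brought into the subject by Bukhgeim \cite{Bu}.

\section{CONSEQUENCES AND SHARPNESS OF THEOREM \ref{main}}

The theorems of this section are proved in Section \ref{cons}.

\subsection{Thin Conductors in an Isotropic Body}
If the background is isotropic there is no ambiguity. Both the background and the conductors embedded in it are determined.

\begin{theorem}\label{iso}
Let $\sigma_1,\sigma_2\in\M(\Om)$ have scalar densities $\sigma_j^a$ and arbitrary singular parts. If $Q_{\sigma_1}=Q_{\sigma_2}$ on $C^1_c(\Gamma)$, then $\sigma_1=\sigma_2$ as measures.
\end{theorem}

\subsection{Neumann Data}
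Suppose that $\sigma^{\pm1}\in L^1(\Om)$. If a current $d\psi$, $\psi\in C^1_c(\Gamma)$, is applied on $\Gamma$ and the rest of the boundary is insulated, the power is
$$Q^N_\sigma(\psi)=\sup\Big\{2\int_{\p\Om}u\,d\psi-\int_\Om\nabla u\cdot\sigma\nabla u\,dx:\ u\in W^{1,1}(\Om)\Big\}.$$

\begin{theorem}\label{neu}
Let $\sigma_j^{\pm1}\in L^1(\Om)$ and $Q^N_{\sigma_1}=Q^N_{\sigma_2}$ on $C^1_c(\Gamma)$. Then \eqref{push} holds a.e.\ for a homeomorphism $F$ of $\Om\cup\Gamma$ with $F|_\Gamma=\id$ and $F^{\pm1}\in W^{1,1}_{loc}(\Om)$.
\end{theorem}

For degenerate $\sigma$ the infimum in \eqref{Q} may decrease if it is taken over $W^{1,1}(\Om)$, as in \cite{ALP2}. That infimum, known for all boundary traces, determines $Q^N_\sigma$. So it too determines $\sigma$ up to a change of variables.

\subsection{Non-uniqueness without Shielding}
The exponent $1$ cannot be lowered for either $\sigma$ or $\sigma^{-1}$. In the unit disc let $\gamma=\big||x|-\frac12\big|$, so that $1/\gamma\in L^p$ for all $p<1$. The circle $|x|=\frac12$ is a perfect insulator for $\gamma$ and a perfect conductor for $1/\gamma$, and in both cases it hides its interior. Condition (M1), however, does more than exclude such shields.

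\begin{theorem}\label{ex}
On the unit disc there are a finite positive semidefinite matrix measure $\sigma$ satisfying {\rm(M2)} and a continuous radial function $\alpha$, arbitrarily close to $1$, such that:

i. $Q_{\alpha\sigma}=Q_\sigma$ on the whole boundary;

ii. the continuous potentials of $\sigma$ separate the points of the closed disc;

iii. there is no homeomorphism $F$ fixing the boundary with $\alpha\sigma=F_*\sigma$.
\end{theorem}

\section{PROOF OF THEOREM \ref{main}}\label{proof}

Until the end of Subsection \ref{inter} we assume that $Q_{\sigma_1}=Q_{\sigma_2}$ on $C^1_c(\Gamma)$ and that $\Gamma\ne\p\Om$. Objects attached to $\sigma_j$ carry a superscript $j$, which is omitted when only one conductivity is involved. We identify $\R^2$ with $\C$ and put $B_r=B(0,r)$.

Functions in $W^{1,1}_{loc}$ are always taken in their precise representatives. These are defined outside a set of zero length and are continuous on almost every line in a given direction. A sequence that converges in $W^{1,1}_{loc}$ has a subsequence that converges outside a set of zero length \cite{EG}.

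\subsection{Preliminary Considerations}
After a diffeomorphism we may assume that $\Om$ is convex, that $\overline\Om\subset B_{1/2}$, and that
$$\Om\subset\C_+=\{x_1>0\},\qquad \Gamma=\p\Om\cap\C_+ .$$
The set $X=\C_+\setminus\overline\Om$ is connected. We put $\sigma=I\,dx$ on $X$ and extend $\sigma$ to $\C$ by the reflection $z^*=-\overline z$. A real function is {\em odd} if $g(z^*)=-g(z)$, and a map is {\em symmetric} if $\chi(z^*)=\chi(z)^*$. We fix a smooth radial function $0\le\eta\le1$ that equals $1$ on $B_3$ and is supported in $B_4$.

Let $\E$ be the energy on $\C$, let $\D$ be the space of odd functions in $C^1_c(\C)$, and let $\HH$ be its completion in the norm $\E^{1/2}$. By (M1) and (M2), $\HH$ is continuously and injectively embedded in $W^{1,1}_{loc}(\C)$. Every odd $C^1$ function of finite energy is in $\HH$. Indeed, $g/|z|\in L^2(\{|z|>1\})$ by Wirtinger's inequality, so $g$ can be cut off at infinity.

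For a bounded functional $\ell$ on $\HH$, define $\G\ell\in\HH$ by $\E(\G\ell,\cdot)=\ell$. An {\em exterior source} is an odd function $\psi\in C_c^\infty(\{|z|>1\})$, regarded as a functional.

\begin{lemma}\label{ext}
If $\psi$ is an exterior source, then $\G^1\psi=\G^2\psi$ in $\{|z|>1\}$.
\end{lemma}

\begin{proof}
We have $\int\psi\,\G\psi=\sup_{\varphi\in\D}\big(2\int\psi\varphi-\E(\varphi)\big)$. A $C^1$ function that vanishes on a smooth curve can be cut off near the curve with a bounded change of its gradient. As $\sigma$ charges neither the imaginary axis nor $\p\Om$, we may restrict to $\varphi$ vanishing near the axis, and the infimum of $\E_\sigma$ over $\varphi+C^1_c(\Om)$ is $Q_\sigma(\varphi|_{\p\Om})$. Thus $\E(\varphi)$ may be replaced by $2\int_X|\nabla\varphi|^2+2Q_\sigma(\varphi|_{\p\Om})$, which does not depend on $j$. The claim follows by polarization.
\end{proof}

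Let $\theta_n\ge0$ be a smooth radial mollifier supported in $B_{1/(2n)}$, and put $A_n=\sigma*\theta_n$. This is a smooth elliptic conductivity, equal to $I$ outside $B_1$. We denote the corresponding objects by $\E_n,\HH_n,\G_n$. Since matrix inversion is convex and order reversing, $A_n^{-1}\le(\sigma^a)^{-1}*\theta_n$. Hence the functions $\|A_n^{-1}\|$ are locally equi-integrable, and
\begin{equation}\label{N}
\sup_n\int_{B_1}N_n<\infty,\qquad N_n=\|A_n\|+\|A_n^{-1}\|.
\end{equation}
We write $g_n\rightharpoonup g$ if $g_n\in\HH_n$, $\sup_n\E_n(g_n)<\infty$ and $g_n\to g$ in $L^1_{loc}$.

\begin{lemma}\label{conv}
i. If $g_n\in\HH_n$ and $\sup_n\E_n(g_n)<\infty$, then the $|\nabla g_n|$ are locally equi-integrable, and a subsequence satisfies $g_n\rightharpoonup g$.

ii. If $g_n\rightharpoonup g$, then $g\in\HH$ and $\E_n(g_n,\varphi)\to\E(g,\varphi)$ for $\varphi\in\D$.

iii. If functionals $\ell_n$ on $\HH_n$ have bounded norms and converge to $\ell$ on $\D$, then $\G_n\ell_n\rightharpoonup\G\ell$.
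\end{lemma}

\begin{proof}
Claim i.\ follows from $(\int_K|\nabla g_n|)^2\le\E_n(g_n)\int_K\|A_n^{-1}\|$ and Rellich's theorem. By Jensen's inequality $\E(g_n*\theta_n)\le\E_n(g_n)$. Weak compactness in $\HH$ therefore gives $g\in\HH$ and $\E(g)\le\liminf\E_n(g_n)$. Apply this inequality to $g_n+t\varphi$, use $\E_n(\varphi)\to\E(\varphi)$, divide by $t$ and let $t\to\pm\infty$. This proves ii., and iii.\ follows from i.\ and ii.
\end{proof}

\begin{lemma}\label{reg}
Suppose that $g_n\to g\in W^{1,1}_{loc}$ in $L^1_{loc}$, that the $|\nabla g_n|$ are locally equi-integrable, and that $\nabla\cdot A_n\nabla g_n=0$ on each compact subset of an open set $O$ for large $n$. Then the $g_n$ are eventually uniformly bounded on each such subset. Along a subsequence,
\begin{equation}\label{regular}
\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{B(z,r)}|g_n-g(z)|=0
\end{equation}
for all $z\in O$ outside a set of zero length.
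\end{lemma}

\begin{proof}
The maximum principle and integration over circles show that the oscillation of $g_n$ on $B(z,r)$ is at most $r^{-1}\int_{B(z,2r)}|\nabla g_n|$. Along a subsequence, $|\nabla g_n|$ converges weakly in $L^1_{loc}$ to some $h$. Finally, $r^{-1}\int_{B(z,2r)}h\to0$ outside a set of zero length \cite[Sect. 2.4.3]{EG}.
\end{proof}

We call $z$ {\em regular} for $(g_n)$ if \eqref{regular} holds.

\subsection{Conjugate Functions as Coordinates}
Let $\mathsf J$ be the rotation by $\pi/2$. An {\em $A_n$-map} is a function $G=g+i\tilde g\in W^{1,2}_{loc}$ with $\nabla\tilde g=\mathsf JA_n\nabla g$. On a simply connected set, every solution $g$ is the real part of an $A_n$-map. By \cite{ALP1}, an equivalent condition is
$$\overline\p G=\nu_1\p G+\nu_2\overline{\p G},\qquad
\nu_1=\frac{A_n^{22}-A_n^{11}-2iA_n^{12}}{\det(I+A_n)},\quad \nu_2=\frac{1-\det A_n}{\det(I+A_n)} .$$
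Here $\sup(|\nu_1|+|\nu_2|)<1$, so $A_n$-maps are quasiregular. Write $\langle g,v\rangle=\nabla g\cdot A_n\nabla v$ and $\langle g\rangle=\langle g,g\rangle$. For an $A_n$-map $V=v+i\tilde v$ and any function $g$,
\begin{equation}\label{wedge}
dg\wedge d\tilde v=\langle g,v\rangle\,dx,\qquad J_V=\langle v\rangle,\qquad |DV|^2\le N_nJ_V .
\end{equation}
Suppose that $V$ has an inverse $T$ defined on a set $Y$. Then \eqref{wedge} gives $\p_1(g\circ T)=(\langle g,v\rangle/\langle v\rangle)\circ T$, and hence
\begin{equation}\label{hod}
\int_Y\p_1(g\circ T)=\int_{T(Y)}\langle g,v\rangle,\qquad
\int_Y|\p_1(g\circ T)|^2\le\int_{T(Y)}\langle g\rangle .
\end{equation}
If $G$ is an $A_n$-map too, the symmetry of $A_n$ gives $dg\wedge d\tilde v=dv\wedge d\tilde g$, that is,
\begin{equation}\label{closed}
d\,\im(G\,dV)=0,\qquad\text{and}\qquad \p_1(g\circ T)=\p_2(\tilde g\circ T).
\end{equation}

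Let $P$ be a polynomial with $P(\zeta^*)=\overline{P(\zeta)}$. Then $\Phi(\zeta)=\int_0^\zeta e^{P}$ is symmetric. We call a symmetric quasiconformal homeomorphism $\chi$ of $\C$ {\em admissible} for $(A_n,P)$ if $\chi(z)=z+O(1/z)$ at infinity and $\Phi\circ\chi$ is an $A_n$-map.

\begin{lemma}\label{cpt}
Admissible maps are conformal in $\{|z|>1\}$ and satisfy $|\chi(z)-z|\le3\min(1,1/|z|)$. Their inverses are equicontinuous and bounded in $W^{1,2}_{loc}$, uniformly in $n$ and $P$.
\end{lemma}

\begin{proof}
Since $\Phi$ is locally conformal, $\chi$ is conformal in $\{|z|>1\}$ and $|D\chi|^2\le N_nJ_\chi$. Koebe's theorem gives $\chi(\overline B_1)\subset\overline B_2$, and the bound for $\chi(z)-z$ follows from the maximum principle. A change of variables gives
$$\int_{B(\zeta,1)}|D\chi^{-1}|^2\le\int_{B(\zeta,4)}\frac{|D\chi|^2}{J_\chi}\le C$$
by \eqref{N}. For a homeomorphism this bounds the oscillation on $B(\zeta,r)$ by $C|\log r|^{-1/2}$, by integration over circles.
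\end{proof}

For $P=0$ the admissible map is the principal solution $f_n=u_n+i\tilde u_n$ of the Beltrami equation above \cite{AIM}. With $x^\sharp=(1-\eta)x_1$ and the exterior source $\psi_0=\Delta x^\sharp$ we have $u_n=x^\sharp+\G_n\psi_0$. Thus $u_n\to u=x^\sharp+\G\psi_0$. By Lemma \ref{ext}, the maps $f_n^1$ and $f_n^2$ have the same limit $f$ in $\{|z|>1\}$, and by Vitali's theorem also in $X$. We pass to a subsequence so that
$$S_n^j:=(f_n^j)^{-1}\to S^j\quad\text{uniformly on $\C$ and weakly in }W^{1,2}_{loc}.$$
Then
\begin{equation}\label{out}
S^1(f(z))=S^2(f(z))=z\qquad\text{if }z\in X\text{ or }|z|>1 .
\end{equation}
The map $S$ is symmetric, proper and onto, and it maps $\overline{\C_+}$ into itself. It need not be injective. As it is a uniform limit of homeomorphisms, the preimages of connected sets are connected.

\begin{lemma}\label{S}
i. For a Borel set $Z$, if $Z$ has zero length then $|S^{-1}Z|=0$, and if $|S^{-1}Z|=0$ then $|Z|=0$.

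ii. The map $g\mapsto g\circ S$ is injective on $\HH$, and for $0\le a<b$
\begin{equation}\label{trace}
\int_{a<|\re w|<b}|g\circ S|^2\,dw\le b\,(b-a)\,\E(g).
\end{equation}
The same inequality holds for $S_n$ and $\E_n$.

iii. There is a set $W=W^*$ of full measure such that, for $j=1,2$, the conditions $w\in W$ and $S^j(w')=S^j(w)$ imply $\re w'=\re w$.
\end{lemma}

\proof
Let $\varphi\in\D$. Since $u_n\circ S_n=\re w$, formula \eqref{hod} and lower semicontinuity give
$$\int\big|\p_1\big((x^\sharp+\varphi)\circ S\big)-1\big|^2\le\lim_n\E_n(\varphi-\G_n\psi_0)=\E(\varphi-\G\psi_0).$$
Here we used $\E_n(\G_n\psi_0)=\int\psi_0\G_n\psi_0\to\E(\G\psi_0)$. The right side can be made arbitrarily small, so $\p_1S\ne0$ a.e. On almost every horizontal line $S$ is absolutely continuous, and there $\int1_Z(S)|\p_1S|=0$ if $Z$ has zero length. This proves the first part of i. The weak continuity of Jacobians gives $\int(\varphi\circ S)J_S=\int\varphi$ for $\varphi\in C_c(\C)$, which proves the second part.

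By i., the composition $g\circ S$ is defined a.e.\ and determines $g$. Inequality \eqref{trace} for $S_n$ follows from \eqref{hod} by integrating along horizontal lines from the imaginary axis, where $g\circ S_n=0$. It passes to the limit for $g\in\D$, and extends to $\HH$ by i.

For iii.\ we apply Lemma \ref{reg} to $u^j_n$. By i., the point $S(w)$ is regular for a.e.\ $w$. If $S(w')=S(w)$ for such a $w$, then $\re w'=u_n(S_n(w'))\to u(S(w))$, and likewise for $\re w$.
\endproof

\subsection{Solutions without Critical Points}

\begin{lemma}\label{match}
For every $P$ as above there are maps $\chi_n^j$, admissible for $(A^j_n,P)$, such that $\chi^1_n-\chi_n^2\to0$ uniformly in $\{|z|\ge2\}$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the real Banach space of symmetric continuous functions on $\overline B_1$. For $t\in[0,1]$ and $h\in\mathcal B$, the linear equation
$$\overline\p\chi=\nu_1\p\chi+\nu_2\,e^{-2it\im P(h)}\,\overline{\p\chi},\qquad\chi=z+O(1/z),$$
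has a unique solution, which is a quasiconformal homeomorphism \cite{AIM}. It is symmetric by uniqueness. For fixed $n$ and some $p>2$, the Neumann series shows that $\chi$ is bounded in $W^{1,p}(B_1)$ and depends continuously on $(t,h)$. So $(t,h)\mapsto\chi|_{\overline B_1}\in\mathcal B$ is continuous with relatively compact range. Its fixed points give maps admissible for $(A_n,tP)$.

The continuation theorem of Leray, Schauder and Browder \cite{Br} says that the fixed points of such a family contain a connected set that meets both $t=0$ and $t=1$. We apply it in $\mathcal B\times\mathcal B$ to the two conductivities at once. This gives a connected set $\mathcal C_n$ of triples $(t,\chi^1,\chi^2)$, on which
$$d=\sup_{|z|\ge2}|\chi^1-\chi^2|$$
is continuous. Choose $\delta>0$ so that $|P(\zeta)-P(\zeta')|\le1$ whenever $\zeta,\zeta'\in B_6$ and $|\zeta-\zeta'|\le\delta$. We claim:

{\em If $(t_n,\chi_n^1,\chi_n^2)\in\mathcal C_n$ along a sequence $n\to\infty$, and either all $t_n=0$ or all $d\le\delta$, then $d\to0$.}

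Granting the claim, for large $n$ we have $d<\delta$ at $t=0$ and $d\ne\delta$ on $\mathcal C_n$. Hence $d<\delta$ on $\mathcal C_n$, and the claim applied at $t=1$ proves the lemma.

To prove the claim we may assume that $t_n\to t$ and that $\chi_n^j\to\chi^j$ locally uniformly in $\{|z|>1\}\cup\{\infty\}$. Put $\Phi_t=\int_0^\zeta e^{tP}$. The function $v_n^j=\re\Phi_{t_n}(\chi^j_n)$ is an odd solution in $\C$. So $\eta v^j_n=\G^j_n\psi_n^j$, where the exterior sources $\psi_n^j$ are supported in $\{3\le|z|\le4\}$ and converge uniformly to some $\psi^j$. Let
$$V=\Phi_t(\chi^1)-\Phi_t(\chi^2).$$
By Lemmata \ref{conv} and \ref{ext},
$$\re V=\G^1\psi^1-\G^2\psi^2=\lim_n\G_n^1(\psi^1-\psi^2)\qquad\text{in }1<|z|<3 .$$
In this annulus, therefore, $V$ is a locally uniform limit of $A^1_n$-maps defined in all of $B_3$. These maps are quasiregular. So the winding number of $V$ is non-negative on every circle $|z|=r\in(2,3)$ on which $V\ne0$.

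On such circles
$$V=(\chi^1-\chi^2)\,e^{tP(\chi^2)}\int_0^1e^{tP(\chi^2+s(\chi^1-\chi^2))-tP(\chi^2)}\,ds .$$
In both cases of the claim the integral has positive real part. Thus the last two factors have winding number zero. The first factor is holomorphic in $\{|z|>1\}$ and vanishes at infinity. Unless it vanishes identically, its winding number is negative on every circle that avoids its zeros. Hence $\chi^1=\chi^2$.
\end{proof}

We now choose $P$. Fix $w\in\C_+$, put $a=\re w$, and fix $L\ge|w|+20$. Let $K=[-L,L]^2$ and $K'=[-L-1,L+1]^2$. Let $m(\zeta)=\big||\re\zeta|-a\big|$, and for small $\e>0$ define
$$Y=K\cap\{m\ge\e\},\qquad Y'=K'\cap\{m\ge\e/2\},\qquad Y''=K'\cap\{m\le\e/4\}.$$
The set $Y'\cup Y''$ consists of five disjoint rectangles. By Runge's theorem there is a polynomial $P_\e$, with the required symmetry, that is as close as we wish to $0$ on $Y'$ and to
$$\frac{(\zeta-w)^2}{\e^2}-\log(\e\sqrt\pi)\qquad\text{on }Y''\cap\C_+ .$$
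On the line $\re\zeta=a$ the exponential of this function is a positive Gaussian of integral one. Let $\Phi_\e=\int_0^\zeta e^{P_\e}$. For each $\e$ we make the approximation so accurate that, by the inverse and implicit function theorems, the following hold.
\begin{itemize}
\item[(a)] There is a symmetric conformal map $\tau:Y\to Y'$ with $(\Phi_\e\circ\tau)'=1$ and $|\tau-\id|+|\tau'-1|\le\e^2$.
\item[(b)] There is a smooth arc $I_\e\subset Y''\cap\C_+$, joining the bottom of $K$ to its top, on which $\re\Phi_\e$ is constant. The measures $d\im\Phi_\e$ on $I_\e$ are positive and converge weakly to the unit mass at $w$ as $\e\to0$.
\end{itemize}
We have no control of $P_\e$ between the rectangles. The next lemma shows that this does not affect the limit.

\begin{lemma}\label{strip}
Let $\e\to0$ and $n\to\infty$ in any manner, and let $\chi$ be admissible for $(A_n,P_\e)$. Then $\chi^{-1}\to S$ uniformly.
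\end{lemma}

\begin{proof}
By Lemma \ref{cpt} we may assume that $\chi^{-1}\to S'$ uniformly, with $S'\in W^{1,2}_{loc}(\C)$, and that $\chi\to\chi_\infty$ locally uniformly in $\{|z|>1\}$. We must show that $S'=S$. By (a), the map $T=\chi^{-1}\circ\tau$ on $Y$ is the inverse of an $A_n$-map.

Let $\lambda$ be the odd Lipschitz function on $\R$ with $\lambda'=0$ on $(a-\e,a+\e)$ and on its mirror image, and $\lambda'=1$ elsewhere. Define $v$ on $B_{10}$ by $v\circ T=\lambda(\re\zeta)$, and extend it continuously by constants across the two gaps between the components of $T(Y)$. Then $v$ is an odd Lipschitz function of $\chi$, and
$$|v-\re\chi|\le3\e,\qquad\int_{B_{10}}\langle v\rangle\le|K|.$$

{\em Step 1: $\chi_\infty=f$.} Let $\varphi\in\D$ be supported in $B_3$. The functions $1_Y\p_1(\varphi\circ T)$ are bounded in $L^2$. Off the lines $\re\zeta=\pm a$ they converge to $\p_1(\varphi\circ S')$ as distributions. Hence they converge weakly in $L^2$, and by \eqref{hod}
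$$\E_n(\eta v,\varphi)=\int_Y\p_1(\varphi\circ T)\to\int_\C\p_1(\varphi\circ S')=0 .$$
Along a subsequence $\eta v\rightharpoonup g\in\HH$. The function $g+(1-\eta)\re\chi_\infty$ is thus a weak solution in $B_3$. In $\{|z|>1\}$ it equals the harmonic function $\re\chi_\infty$. It differs from $x^\sharp$ by an element of $\HH$, so it equals $u$.

It follows that $\chi_\infty=f$. Consequently $S'=S$ on $f(\{|z|>1\})$, and both maps send the complement of this set into $\overline B_1$. In particular $\eta\circ S'=\eta\circ S$.

{\em Step 2: convergence in energy.} We have
$$\int\eta\langle v\rangle=\int_Y\eta\circ T\to\int\eta\circ S,\qquad
\int\eta\langle u_n\rangle=\int\eta\circ S_n\to\int\eta\circ S .$$
As $u_n$ is a solution, Step 1 gives
$$\int\eta\langle u_n,v-u_n\rangle=-\int(v-u_n)\nabla\eta\cdot\nabla u_n\to0 .$$
Together these imply $\int\eta\langle v-u_n\rangle\to0$.

{\em Step 3.} Let $\Pi=f_n\circ T$. Where $|T|\ge2$, the map $\Pi-\id$ and its derivative tend to zero uniformly, by Step 1. On the rest of $Y$ we apply \eqref{hod} to $u_n-v$ and use Step 2. With \eqref{closed} we obtain
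$$\|\p_1\re\Pi-1\|_{L^2(Y)}=\|\p_2\im\Pi-1\|_{L^2(Y)}\to0 .$$
We integrate the first expression along horizontal segments, starting from the vertical sides of $K$ or from the imaginary axis, where $\re\Pi=0$. We integrate the second along vertical segments from the bottom of $K$. This gives $\|\Pi-\id\|_{L^2(Y)}\to0$. Since $T=S_n\circ\Pi$ and the $S_n$ are equicontinuous, $S'=S$ on $K$. Outside $K$ this holds by Step 1.
\end{proof}

\subsection{Interior Values of Solutions}\label{inter}

\begin{lemma}\label{value}
Let $w,a,L$ be as above and $D=[a,L]\times[-L,L]$. For $j=1,2$ suppose that $g^j_n\rightharpoonup g^j$, that $\nabla\cdot A_n^j\nabla g_n^j=0$ in a fixed neighbourhood of $S^j(D)$ for large $n$, and that $S^j(w)$ is regular for $(g_n^j)$. If $g^1=g^2$ in $\{|z|>L-5\}$, then
$$g^1(S^1(w))=g^2(S^2(w)).$$
\end{lemma}

\begin{proof}
Let $\chi_n^j$ be given by Lemma \ref{match} for $P_\e$, and let $D_\e$ be the closed part of $K$ to the right of $I_\e$. By Lemma \ref{strip}, for small $\e$ and large $n$ the set $(\chi^j_n)^{-1}(D_\e)$ lies in a fixed compact subset of the given neighbourhood. Near this closed Jordan domain, $g_n^j$ is the real part of an $A^j_n$-map $G_n^j$. Put $\widehat G_n^j=G_n^j\circ(\chi_n^j)^{-1}$, normalized to be real at the point $L$. By \eqref{closed} the continuous form $\im(\widehat G_n^j\,d\Phi_\e)$ is weakly closed, so its integral over $\p D_\e$ vanishes.

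Keep $\e$ fixed and let $n\to\infty$. Near the connected set $\p D_\e\cap\p K$ the functions $\widehat G^j_n$ are holomorphic. There the difference of their real parts tends to zero, by Lemma \ref{match} and the assumption $g^1=g^2$. Hence $\widehat G_n^1-\widehat G_n^2\to0$ uniformly on this set. On $I_\e$ we have $d\re\Phi_\e=0$. Therefore
$$\int_{I_\e}g_n^1\circ(\chi_n^1)^{-1}\,d\im\Phi_\e-\int_{I_\e}g_n^2\circ(\chi_n^2)^{-1}\,d\im\Phi_\e\to0 .$$
Choose $n=n(\e)\ge1/\e$ so that this difference is at most $\e$ in absolute value, and let $\e\to0$. The integrands are uniformly bounded by Lemma \ref{reg}. By (b), Lemma \ref{strip} and \eqref{regular}, the two integrals tend to $g^1(S^1(w))$ and $g^2(S^2(w))$.
\end{proof}

\begin{lemma}\label{space}
The spaces $\{g\circ S^j:g\in\HH^j\}$, $j=1,2$, coincide. If $g^1\circ S^1=g^2\circ S^2$ a.e., then $\E^1(g^1)=\E^2(g^2)$.
\end{lemma}

\begin{proof}
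For bounded odd functions $\rho,\rho'$ with bounded support, put
$$\ell^j_\rho(g)=\int\rho\,(g\circ S^j)\,dw,\qquad b^j(\rho,\rho')=\ell^j_{\rho'}(\G^j\ell^j_\rho).$$
By Lemma \ref{S} and the Riesz representation theorem, an odd function $h\in L^2_{loc}$ has the form $g\circ S^j$ with $\E^j(g)\le C$ if and only if $|\int\rho h|^2\le C\,b^j(\rho,\rho)$ for all $\rho$. So it suffices to prove that $b^1=b^2$. We fix a large $L$ and consider functions supported in $B=B_{L-20}$.

{\em Step 1.} Let $\psi$ be an exterior source supported in $\{|z|>2L\}$, and let $g_n^j=\G_n^j\psi$. By Lemmata \ref{reg} and \ref{S}, along a subsequence the points $S^j(w)$ are regular for a.e.\ $w\in B$. Lemmata \ref{ext} and \ref{value} give
$$(\G^1\psi)\circ S^1=(\G^2\psi)\circ S^2\qquad\text{a.e.\ in }B .$$
Hence $\int\psi\,\G^j\ell_\rho^j=\ell^j_\rho(\G^j\psi)$ does not depend on $j$, and $\G^1\ell^1_\rho=\G^2\ell^2_\rho$ in $\{|z|>2L\}$. Both functions are harmonic in $\{|z|>L-5\}$, so they agree there.

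{\em Step 2.} We claim that $b^1(\rho,\rho')=b^2(\rho,\rho')$ if $\rho$ is supported in $\{|\re w|\le a_0\}$ and $\rho'$ in $\{|\re w|\ge a_0\}$. The forms $b^j$ are continuous on $L^2(B)$. We may therefore assume that $\rho$ vanishes outside a compact set $C\subset W\cap\{|\re w|\le a_0\}$, where $W$ is as in Lemma \ref{S}.

Let $g_n^j=\G^j_n\ell_n^j$ with $\ell_n^j(g)=\int\rho\,(g\circ S^j_n)$. By \eqref{trace} and Lemma \ref{conv}, $g^j_n\rightharpoonup\G^j\ell_\rho^j$. Moreover $g_n^j$ is a solution outside $S^j_n(C)$, so Lemma \ref{reg} applies with $O=\C\setminus S^j(C)$. If $w\in B$ and $\re w>a_0$, then $S^j(D)\subset O$ by Lemma \ref{S}.iii. By Step 1, Lemma \ref{value} applies for almost every such $w$. It gives
$$(\G^1\ell^1_\rho)(S^1(w))=(\G^2\ell^2_\rho)(S^2(w)),$$
and the claim follows.

{\em Step 3.} Write a general $\rho$ as $\sum_k\rho_k$, where $\rho_k$ is its restriction to $\{k\delta\le|\re w|<(k+1)\delta\}$. By \eqref{trace}, the functional $\ell^j_{\rho_k}$ has norm $O(\delta)$. There are $O(1/\delta)$ terms, so Step 2 and the symmetry of $b^j$ yield
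$$(b^1-b^2)(\rho,\rho)=\sum_k(b^1-b^2)(\rho_k,\rho_k)=O(\delta).$$
We let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume first that the data agree and that $\Gamma\ne\p\Om$.

{\em The fibres of $S^1$ and $S^2$.} Let $y\in\C$, and suppose that the continuum $C=S^1((S^2)^{-1}(y))$ meets $\C_+$. We show that $C$ is a point. If not, it contains a non-degenerate continuum $C'\subset\C_+$, and some coordinate $x_i$ maps $C'$ onto an interval of positive length. Choose $\varphi\in\D$ with $\varphi=x_i$ on $C'$. By Lemma \ref{space}, $\varphi\circ S^1=g\circ S^2$ a.e.\ for some $g\in\HH^2$.

Condition (M2), applied to the functions $\xi\cdot(x-x_0)\,\eta(k(x-x_0))$, shows that $\sigma_2$ has no atoms. So the functions in $\D$ that are constant near $y$ are dense in $\HH^2$. Let $\psi_k\to g$ be such functions. By Lemma \ref{space} there are $\varphi_k\in\HH^1$ with
\begin{equation}\label{fib}
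\varphi_k\circ S^1=\psi_k\circ S^2\quad\text{a.e.},
\end{equation}
and $\varphi_k\to\varphi$ in $\HH^1$, hence in $W^{1,1}_{loc}$. After passing to a subsequence, for a.e.\ $t$ the $\varphi_k$ are continuous on the line $\Lambda_t=\{x_i=t\}$ and converge there locally uniformly to $\varphi$.

By the coarea formula for real-valued Sobolev functions \cite{MSZ}, a set of zero area meets almost every level set $(S^1)^{-1}(\Lambda_t)$ in zero length. These level sets are closed, connected and unbounded, so their non-empty relatively open subsets have positive length. Both sides of \eqref{fib} are continuous on them. Thus, for a.e.\ $t$, equation \eqref{fib} holds everywhere on $(S^1)^{-1}(\Lambda_t)$, and so $\varphi_k=\psi_k(y)$ on $C\cap\Lambda_t$. It follows that $\psi_k(y)\to t$ for almost every $t$ in an interval, which is absurd.

{\em Construction of $F$.} We have shown that if $S^1(w)\in\C_+$, then $S^1$ is constant on the $S^2$-fibre of $w$. This fibre does not contain $w^*$, so $S^2(w)\in\C_+$. The same holds with the indices interchanged. Since both maps are proper and onto, the relation
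$$F\circ S^1=S^2$$
defines a homeomorphism $F$ of $\C_+$. By \eqref{out} it is the identity on $X\cup\Gamma$, so it maps $\Om$ onto $\Om$ and preserves orientation.

Let $\varphi\in C^1_c(\C_+)$, extended as an odd function. By Lemmata \ref{space} and \ref{S}.i, we have $\varphi\circ F\in\HH^1$ and $\E^1(\varphi\circ F)=\E^2(\varphi)$, and the functions $\varphi\circ F$ are dense in $\HH^1$. The same holds for $F^{-1}$. Subtracting the energy in $X$, we get $\sigma_2=F_*\sigma_1$.

{\em Regularity of $F$.} Taking for $\varphi$ the coordinates times cut-off functions, we see that $F\in W^{1,1}_{loc}(\Om)$. The gradients of the functions $\varphi\circ F$ lie in the range of $DF^t$, and by density they approximate any constant vector in $L^1_{loc}(\Om)$. So $J_F\ne0$ a.e., and $J_F>0$ a.e.\ as $F$ preserves orientation. The same is true of $F^{-1}$. By the area formula both maps preserve sets of zero area.

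For continuous $\varphi,\psi\in H(\sigma)$ the energy measure of $\varphi$ satisfies
\begin{equation}\label{em}
\int\psi\,\nabla\varphi\cdot\sigma\nabla\varphi=\E_\sigma(\psi\varphi,\varphi)-\tfrac12\E_\sigma(\psi,\varphi^2),
\end{equation}
see \cite[Sect. 3.2]{FOT}. Hence $F$ carries the measure $\nabla(\varphi\circ F)\cdot\sigma_1\nabla(\varphi\circ F)$ to $\nabla\varphi\cdot\sigma_2\nabla\varphi$ for $\varphi\in C^1_c(\Om)$. Comparing the absolutely continuous parts gives \eqref{push}.

{\em The case $\Gamma=\p\Om$.} We apply the above to $\p\Om\setminus\{p\}$. The map $F$ extends to the one-point compactification $\overline\Om$ of $\overline\Om\setminus\{p\}$. The $C^1$ functions that are constant near $p$ approximate every $C^1$ function both uniformly and in energy. So $\sigma_2=F_*\sigma_1$ holds on $\overline\Om$.

{\em The converse.} Let $\sigma_2=F_*\sigma_1$ and $\varphi\in C^1_c(\Om\cup\Gamma)$. The function $h=\varphi\circ F-\varphi\in H(\sigma_1)$ is continuous and vanishes on $\p\Om$. We check that it lies in the closure of $C_c^1(\Om)$. By (M2), a sequence of bounded energy that converges in $L^1$ converges weakly in $H(\sigma_1)$. Let $h_k\to h$ with $h_k\in C^1(\overline\Om)$, and let $\beta$ be a bounded smooth function that vanishes near $0$ and has $|\beta'|\le1$. Then $\beta(h)$ is the weak limit of $\omega\,\beta(h_k)$ for a suitable cut-off function $\omega\in C^1_c(\Om)$. In turn, $h$ is a weak limit of such functions $\beta(h)$.

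Therefore $Q_{\sigma_1}(\varphi|_{\p\Om})\le\E_{\sigma_1}(\varphi\circ F)=\E_{\sigma_2}(\varphi)$. This gives $Q_{\sigma_1}\le Q_{\sigma_2}$, and equality follows by symmetry. \qed

\section{PROOFS OF THE CONSEQUENCES AND OF SHARPNESS}\label{cons}

{\bf Proof of Theorem \ref{iso}.}
By \eqref{push}, $DF\,DF^t$ is a multiple of the identity, and $J_F>0$ a.e. Thus $\overline\p F=0$, and $F$ is holomorphic by Weyl's lemma. It is the identity on $\Gamma$, hence everywhere. Now \eqref{em} gives $\sigma_1=\sigma_2$. \qed

\medskip
{\bf Proof of Theorem \ref{neu}.}
The matrix $\hat\sigma=\sigma/\det\sigma=\mathsf J^t\sigma^{-1}\mathsf J$ also satisfies $\hat\sigma^{\pm1}\in L^1$. Let $\Psi\in C^1(\overline\Om)$ extend $\psi$. Then $Q_{\hat\sigma}(\psi)$ is the squared distance in $L^2(\sigma^{-1})$ from $\mathsf J\nabla\Psi$ to $\mathsf J\nabla C^1_c(\Om)$. The dual space is $L^2(\sigma)\subset L^1$. The annihilator of $\mathsf J\nabla C_c^1(\Om)$ consists of its curl-free fields, that is, of the gradients of $W^{1,1}$ functions of finite energy. Hilbert space duality therefore gives $Q_{\hat\sigma}=Q^N_\sigma$. We apply Theorem \ref{main} to $\hat\sigma_1$ and $\hat\sigma_2$. As \eqref{push} preserves determinants, it holds for $\sigma_1$ and $\sigma_2$ too. \qed

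\medskip
{\bf Proof of Theorem \ref{ex}.}
Let $M$ be the probability measure on the circle that divides the mass of every dyadic arc between its halves in the ratio $1:2$. It has full support and no atoms. In the coordinates $z=e^{-t+i\theta}$ we define $\sigma$ by
$$\E_{\alpha\sigma}(\varphi)=\int_0^\infty\alpha(t)\Big(\int|\p_t\varphi|^2\,dM(\theta)+\int|\p_\theta\varphi|^2\,d\theta\Big)dt .$$
This is a finite measure. For a sequence as in (M2) we have $\p_\theta\varphi_k\to0$ in $L^2$, so $\sup_\theta|\varphi_k|\to0$ in $L^1_{loc}(dt)$. The limit of $\p_t\varphi_k$ in $L^2(dt\,dM)$ thus vanishes as well, and (M2) holds.

Let $\phi_0=1,\phi_1,\dots$ be an orthonormal basis of $L^2(M)$ with $-\phi_k''=\kappa_k^2\phi_kM$. These functions are $C^1$. The numbers $1/\kappa_k$, $k\ge1$, are the singular values of the inclusion $H^1/\R\to L^2(M)/\R$. Testing it on the primitives of the Haar functions of the dyadic arcs $I$, we get
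\begin{equation}\label{bl}
\sum_{k\ge1}\frac1{\kappa_k}\le\sum_I\sqrt{|I|\,M(I)}=\sqrt{2\pi}\sum_{l\ge0}\Big(\sqrt{\tfrac16}+\sqrt{\tfrac13}\Big)^l<\infty .
\end{equation}
By separation of variables, $Q_{\alpha\sigma}$ is diagonal in this basis. For $k\ge1$ the potential with boundary value $\phi_k$ is $y_k(t)\phi_k(\theta)$, where $y_k$ is the decaying solution of
\begin{equation}\label{ode}
(\alpha y')'=\kappa_k^2\,\alpha y,\qquad y(0)=1 .
\end{equation}
Its energy is $-\alpha(0)y_k'(0)$. For $\alpha=1$ we have $y_k=e^{-\kappa_kt}$, with energy $\kappa_k$. By Sturm's comparison theorem, $\phi_k$ changes sign on any given arc when $k$ is large. This proves ii.

We look for $\alpha=\exp(2\int_0^tq)$ with $q$ small in $L^1(\R_+)$. In the convolution algebra $L^1(\R_+)$ consider the equation
$$r_t=q(t+\cdot)-\int_t^\infty q(s)\,(r_s*r_s)(\cdot-s+t)\,ds,\qquad t\ge0 .$$
By the contraction principle it has a unique small solution, bounded and continuous in $t$. The solution depends analytically on $q$, and $r_0=q+O(\|q\|_1^3)$. The function $R(t)=\int r_t(s)e^{-2\kappa_ks}ds$ is small and satisfies $R'=2\kappa_kR-q(1-R^2)$. This is the Riccati form of \eqref{ode}, and
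$$-\frac{y_k'}{y_k}=\kappa_k\,\frac{1+R}{1-R}.$$
So i.\ holds if the Laplace transform of $r_0$ vanishes at all the points $2\kappa_k$, $k\ge1$.

By \eqref{bl} there is a Blaschke product $\mathsf B$ in $\{\re s>-1\}$, real on the real axis, with these zeros. By the Paley--Wiener theorem, $\mathsf B(s)/(s+2)$ is the Laplace transform of a real function $h\ne0$ with $e^th\in L^2(\R_+)$. In particular $h\in L^1(\R_+)$. For small $c>0$ the inverse function theorem gives a small $q\ne0$ with $r_0=ch$. The corresponding $\alpha$ is continuous on the closed disc, close to $1$ and not constant, and it satisfies i.

Suppose that $\alpha\sigma=F_*\sigma$ for a homeomorphism $F$ fixing the boundary. The potentials $y_k\phi_k$ are limits of $C^1$ competitors, both uniformly and in energy. The proof of the converse part of Theorem \ref{main} uses only (M2), and it shows that $(y_k\phi_k)\circ F$ is a minimizer for $\sigma$. Hence
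$$(y_k\phi_k)\circ F=e^{-\kappa_kt}\phi_k .$$
Thus $F$ preserves each sector between consecutive zeros of $\phi_k$, and therefore each radius. On a radius where no $\phi_k$ vanishes we obtain $y_k=e^{-\kappa_kp(t)}$ with $p$ independent of $k$. Then \eqref{ode} reads
$$(\alpha p')'=\kappa_k\,\alpha\,(p'^2-1)\qquad\text{for all }k\ge1 .$$
This forces $p'=1$ and $\alpha'=0$, a contradiction. \qed

\end{document}
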